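\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}
\def\A{\mathbb{A}}\def\qb{\bar{\QQ}}\def\ay{\mathbf{i}}\def\ve{\varepsilon}
\def\CH{\mathrm{CH}}\def\GL{\mathrm{GL}}\def\GSp{\mathrm{GSp}}
\def\Ad{\mathrm{Ad}}\def\diag{\mathrm{diag}}\def\im{\operatorname{Im}}
\def\Fi{\mathsf{F}_{\infty}}\def\E{\mathcal{E}}\def\fH{\mathfrak{H}}
\def\ba{\bar\alpha}\def\bb{\bar\beta}\def\bg{\bar\gamma}

\begin{document}

\title{Beilinson's formula for $K_2$ of automorphic Calabi--Yau motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the rank 4 weight 3 Calabi--Yau motive of a non-lift paramodular newform of weight 3 and any level. We construct $K_2$-cycles on the Siegel threefold whose regulators span the Deligne cohomology of $M$. Over every imaginary quadratic field $K$, we prove that their rank two regulator equals $L''(M_K,1)$ up to a nonzero algebraic factor, as Beilinson's conjecture predicts. Over $\QQ$, we show that the formula for $L'(M,1)$ is equivalent to Deligne's conjecture for the central values of the Dirichlet twists of $M$, and we prove both when $M$ has an imaginary quadratic self-twist.
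\end{abstract}
\maketitle

\section{Introduction}

When a regulator can be computed by unfolding an integral, the answer usually contains more than one asked for. For example, pairing the symbol of two modular units with a weight 2 newform $f$ gives the product $L'(f,0)\,L(f\otimes\nu,1)$. To extract from this a statement about $L'(f,0)$, Beilinson \cite{Be} needed two facts about the second factor: it is nonzero for some Dirichlet character $\nu$, and it is a period of the motive of $f$. Modular symbols supply both.

Next in line after elliptic curves, among motives of odd weight, are the Calabi--Yau motives $M$ of weight 3 with Hodge numbers $(1,1,1,1)$. Here $L(M,s)$ has a simple zero at $s=1$, and Beilinson predicts a cycle $\xi\in\CH^3(\,\cdot\,,2)$ for which $L'(M,1)$ is a multiple of
\begin{equation}\label{eR}
R(\xi):=(2\pi\ay)^{-4}\det\begin{pmatrix}\int_{\gamma_1}\omega_0&\int_{\gamma_1}r(\xi)\\[2pt] \int_{\gamma_2}\omega_0&\int_{\gamma_2}r(\xi)\end{pmatrix}.
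\end{equation}
In this formula $\omega_0$ is the algebraic holomorphic 3-form, $r$ is the real regulator, and $\gamma_1,\gamma_2$ span the 3-cycles invariant under complex conjugation. Golyshev and Kerr \cite{GK} constructed such cycles in a hypergeometric family and confirmed the prediction numerically on several fibers.

Our aim is to prove formulas of this kind. Every irreducible Calabi--Yau motive of this type over $\QQ$ is expected to occur in $H^3$ of a Siegel threefold $Y$, as the motive of a non-lift paramodular newform of weight 3. \emph{From now on $M$ is the motive of any such newform}; see \S\ref{Smot}. We fix $\qb\subset\CC$ and write $a\sim b$ for $a\in\qb^{\times}b$. The argument has three steps.

\subsection*{(i) Cycles from products of modular curves}
A product of two modular curves is a divisor in $Y$, and a unit on each factor gives a class in $\CH^3(Y,2)$. Let $\chi$ be a trivial or quadratic character and $K$ the field it cuts out. For a cycle on $Y_K$ in the $\chi$-eigenspace, define $R$ by \eqref{eR}, with $\gamma_1,\gamma_2$ of sign $\chi(-1)$.

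\begin{thA}
For every $M$ and $\chi$ there is a cycle $\xi_\chi\in\CH^3(Y_K,2)^{\chi}\otimes\qb$ with $R(\xi_\chi)\neq0$. Thus the regulator maps onto the Deligne cohomology of $M(3)\otimes\chi$, after extension of scalars. The cycle extends to $K_2'$ of every flat model of $Y_K$ over $\mathcal{O}_K$ to which the universal abelian surface extends.
\end{thA}

\subsection*{(ii) Two integrals from a single form}
The regulator of $\xi_\chi$ is detected by a harmonic $(1,2)$-form, and again the answer contains an unwanted central value. A second component of the same form computes products of two central values. To compare the results with the periods of $M$, extend $\omega_0$ to an algebraic basis $\omega_0,\omega_1$ of $F^2M_{\mathrm{dR}}$, take bases $\gamma_i^{\pm}$ of the cycles of each sign, and put
$$P^{\pm}:=(2\pi\ay)^{-2}\det\Big(\int_{\gamma^{\pm}_i}\omega_j\Big).$$
Up to algebraic factors, Deligne's conjecture \cite{De} says that $L(M\otimes\nu,2)\in\qb\,P^{-\nu(-1)}$. It turns out that a single number measures the possible failure of both conjectures.

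\begin{thB}
There is a constant $\lambda\in\CC^{\times}$, depending only on $M$, such that
$$L'(M\otimes\chi,1)\sim\lambda^{\chi(-1)}R(\xi_\chi)\qquad\text{and}\qquad L(M\otimes\nu,2)\in\qb\,\lambda^{-\nu(-1)}P^{-\nu(-1)}$$
for all $\chi$ as above and all Dirichlet characters $\nu$. Moreover, $L'(M,1)\sim R(\xi_1)$ if and only if Deligne's conjecture holds up to algebraic factors for all $M\otimes\nu$.
\end{thB}

\subsection*{(iii) Rank two regulators}
The two signs carry opposite powers of $\lambda$, so that $\lambda$ cancels over an imaginary quadratic field. This gives our main result.

\begin{thC}
For every $M$ and every imaginary quadratic field $K$, with character $\chi$, the function $L(M_K,s)$ has a double zero at $s=1$, and
$$L''(M_K,1)\sim R(\xi_1)R(\xi_\chi).$$
The right side is Beilinson's regulator determinant for $\xi_1,\xi_\chi\in\CH^3(Y_K,2)\otimes\qb$. If the newform is its own twist by $\chi$, then also $L'(M,1)\sim R(\xi_1)$.
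\end{thC}

\subsection*{What was known, and what is left?}
The cycles are of the type studied by Lemma \cite{Le} and by Loeffler, Skinner and Zerbes \cite{LSZ}. Following work of Kings \cite{Ki} on Hilbert modular surfaces, Lemma related their regulators to the spin $L$-function. His formula involves the ``occult'' period of Harris \cite{Ha2} and requires regular coefficients, which excludes Calabi--Yau motives. Related formulas for other groups are in \cite{PS,BCLR}. What is new here is the Calabi--Yau case, with unconditional nonvanishing, and the replacement of all automorphic periods by periods of $M$.

Several ingredients belong to others. The coherent interpretation of central values in \S\ref{Scoh} is due to Harris \cite{Ha2} and to Loeffler, Pilloni, Skinner and Zerbes \cite{LPSZ}. The Whittaker function of \S\ref{SW} is that of Oda and Moriyama \cite{Mo}; we rederive it to obtain the components we need. The deep inputs are Arthur's classification, the nonvanishing theorem of Radziwi{\l}{\l} and Yang \cite{RY}, and the Petersson norm formulas of Chen \cite{Ch} (extending his work with Ichino) and of Furusawa and Morimoto \cite{FM}.

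These are results on the weak form of Beilinson's conjecture. We do not bound the rank of motivic cohomology from above, and we do not extend the cycles to a compactification of $Y$. We do not prove that $\lambda$ is algebraic in general, and we do not treat $L''(M,0)$. Transporting the theorems to the hypergeometric threefolds of \cite{GK} would require their modularity and a correspondence with $Y$.

\subsection*{Outline of the paper}
In \S\ref{Sprim} we reduce the determinants $R$ and $P^+P^-$ to cup products. In \S\ref{SW} we solve the differential equations for the Whittaker coefficient of a harmonic form, and in \S\ref{SN} we insert the solution into Novodvorsky's integral. The period relation is proved in \S\ref{Sper}. The cycles are constructed, and the theorems deduced, in \S\ref{SK2}.

\section{A primer on the motive and its regulator}\label{Sprim}

\subsection{The motive}\label{Smot}
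Let $G=\GSp_4$, with its subgroup $H=\GL_2\times_{\det}\GL_2$. The Siegel threefold of neat level $U$ is a smooth variety over $\QQ$ with
$$Y(\CC)=G(\QQ)^+\backslash\fH_2\times G(\A_f)/U,\qquad \fH_2\ni Z=\begin{pmatrix}\tau_1&z\\ z&\tau_2\end{pmatrix},\quad\tau_j=x_j+\ay y_j.$$
The Shimura surface $\iota\colon Y_H\to Y$ is given by $z=0$. We shrink $U$ whenever convenient. This changes integrals by rational factors, and lets us take $\iota$ to be a closed immersion.

A non-lift paramodular newform of weight 3 and level $N$ amounts to a globally generic cuspidal representation $\Pi$ of $G(\A)$ with trivial central character and cuspidal transfer to $\GL_4$, such that $\Pi_\infty$ is the discrete series with Blattner parameter $(3,-1)$. We use the following standard facts.
\begin{itemize}
\item $\Pi$ is tempered \cite{Ca}, and $\Pi_f$ is defined over a number field.
\item Both $\Pi$ and $\Pi^{\mathrm{hol}}_\infty\otimes\Pi_f$ occur once in the discrete spectrum, where $\Pi^{\mathrm{hol}}_\infty$ is holomorphic of scalar weight 3 \cite{Ar,GT}.
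\item In $H^*(Y)$ and in $H^*_c(Y)$, the generalized eigenspace of $\Pi$ for the unramified Hecke operators lies in degree 3 and is represented by harmonic cusp forms \cite{We}, \cite[\S10]{LSZ}.
\item The paramodular group of level $N$ fixes a line in $\Pi_f$, whose Whittaker function is nonzero at $1$. It fixes no nonzero vector in the other members of the packet \cite{RS}.
\end{itemize}
Let $M_\CC$ be the space of paramodular invariants in this eigenspace. It has Hodge numbers $(1,1,1,1)$, and Betti and de Rham $\qb$-structures $M_B$ and $M_{\mathrm{dR}}$. It also carries the $\CC$-linear involution $\Fi$ induced by complex conjugation on $Y(\CC)$. The pairing $\langle a,b\rangle:=(2\pi\ay)^{-3}\int_Ya\wedge b$ is perfect and $\qb$-valued on $M_{\mathrm{dR}}$.

We write $L$ for Euler products over the finite primes, $L^S$ when the primes in $S$ are omitted, and $\Lambda$ for completed $L$-functions. Thus $L(M\otimes\nu,s)=L(s-\frac32,\Pi\otimes\nu)$, with gamma factor $\Gamma_\CC(s)\Gamma_\CC(s-1)$. By temperedness, every Euler factor at $s=2$ or $3$ lies in $\qb^{\times}$. For $\chi^2=1$, the functional equation shows that $L(M\otimes\chi,1)=0$ and
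\begin{equation}\label{eFE}
L'(M\otimes\chi,1)\sim\pi^{-4}L(M\otimes\chi,3)\neq0.
\end{equation}

\subsection{Two determinants}
Let $\eta_0$ be a harmonic form spanning $M^{1,2}$; it will be normalized in \S\ref{SW}. Put
$$\Omega:=\langle\omega_1,\eta_0\rangle,\qquad Q(\omega):=\int_Y\omega\wedge\Fi\omega,\qquad \E:=\qb[G(\A_f)]\,\eta_0 .$$
Since $\Pi$ does not occur in $H^4$, the $M$-part of $H^4_{\mathcal{D}}(Y_\CC,\RR(3))\otimes\CC$ is
$$M_\CC/(M^{3,0}+M^{0,3})\cong M^{2,1}\oplus M^{1,2}.$$
We let $r(\xi)$ denote the component of the regulator in this space. If $\xi$ lies in the $\chi$-eigenspace and $\ve=\chi(-1)$, then $r(\xi)$ lies on the line $\Fi=\ve$. This line is the complexified Deligne cohomology of $M(3)\otimes\chi$.

\begin{lem}\label{ldet}
We have $R(\xi)=2(2\pi\ay)^{-2}P^{\ve}\langle r(\xi),\eta_0\rangle/\Omega$ and $P^+P^-\sim\pi^2\Omega^2Q(\omega_0)/Q(\eta_0)$.
\end{lem}
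\begin{proof}
Replacing $\omega_1$ by its $(2,1)$-component changes neither $P^{\pm}$ nor $\Omega$. Then $r(\xi)=x(\omega_1+\ve\Fi\omega_1)$ with $x\Omega=\langle r(\xi),\eta_0\rangle$, and $\int_{\gamma_i^\ve}r(\xi)=2x\int_{\gamma_i^\ve}\omega_1$. This gives the first formula.

As $\Fi$ reverses orientation, its two eigenspaces in $M_B$ are in perfect duality under $\int_Y$. Writing $\omega^{\pm}=\frac12(\omega\pm\Fi\omega)$, we get
$$\pi^4P^+P^-\sim\det\Big(\int_Y\omega_i^+\wedge\omega_j^-\Big)=\det\Big({-\frac12}\int_Y\omega_i\wedge\Fi\omega_j\Big)\sim Q(\omega_0)Q(\omega_1).$$
Finally, write $\Fi\omega_1=c\,\eta_0$. Then $Q(\omega_1)=c(2\pi\ay)^3\Omega$ and $(2\pi\ay)^3\Omega=-c\,Q(\eta_0)$, so $Q(\omega_1)\sim\pi^6\Omega^2/Q(\eta_0)$.
\end{proof}

\subsection{Regulator currents}
Because $Y$ is not compact, some care is needed in pairing a regulator with a cusp form. The main theorem of \cite{BCLR} is that Deligne--Beilinson cohomology is computed by tempered currents, compatibly with pushforward. Explicitly, $H^4_{\mathcal{D}}(Y_\CC,\RR(3))$ consists of pairs $(S,T)$, where $S$ is a closed 4-current in $F^3$ and $T$ is an $\RR(2)$-valued 3-current with $dT=\operatorname{Re}S$. These are taken modulo pairs $(dS',dT'-\operatorname{Re}S')$ with $S'$ of type $(3,0)$.

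Any $\eta\in\E$ is closed, rapidly decreasing and of type $(1,2)$. So $(S,T)\mapsto(2\pi\ay)^{-3}T(\eta)$ is well defined and Hecke equivariant. Denote its value on the regulator of $\xi$ by $[\xi,\eta]$; then $[\xi,\eta_0]=\langle r(\xi),\eta_0\rangle$.

For units $g_1,g_2$ on $Y_H$ and $\xi=\iota_*\{g_1,g_2\}$, we have up to sign
$$T=2\pi\ay\,\iota_*\big(\log|g_1|\,(\partial-\bar\partial)\log|g_2|-\log|g_2|\,(\partial-\bar\partial)\log|g_1|\big).$$
Only the $\partial$-terms pair with $\eta$, and their contributions agree by Stokes' theorem. Hence
\begin{equation}\label{ereg}
[\iota_*\{g_1,g_2\},\eta]=\pm(2\pi\ay)^{-2}\int_{Y_H}\log|g_1|\,\mathrm{dlog}\,g_2\wedge\eta .
\end{equation}

\section{Differential equations for the Whittaker form}\label{SW}

\subsection{The system}
On $\fH_2$ put $y=y_2$, $v=\im(z)/y$, $t=y_1-v^2y$, and
$$\alpha=d\tau_1-2v\,dz+v^2d\tau_2,\qquad\beta=dz-v\,d\tau_2,\qquad\gamma=d\tau_2.$$
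These forms are invariant under the standard maximal unipotent subgroup. They satisfy
\begin{equation}\label{estr}
dt=\im\alpha,\quad y\,dv=\im\beta,\quad d\alpha=-2\,dv\wedge\beta,\quad d\beta=-dv\wedge\gamma,\quad d\gamma=0.
\end{equation}
A unitary coframe is $(a,b,c)=(\alpha/t,\ \beta\sqrt{2/(ty)},\ \gamma/y)$. We omit wedge signs below. Under $\mathrm{U}(2)$, the primitive $(1,2)$-forms split into the line spanned by $a\bar a\bar b+c\bar b\bar c+b\bar a\bar c$ and its 5-dimensional orthogonal complement. The form $\eta_0$ takes values in the latter, which corresponds to the minimal $\mathrm{U}(2)$-type of $\Pi_\infty$.

Fix $g\in G(\A_f)$ and a sign $\delta$. The Whittaker coefficient of $\eta_0$ at $g$, for the character $e^{2\pi\ay(-v+\delta x_2)}$, is therefore this character times
\begin{equation}\label{eans}
\begin{split}
w_0\,\alpha\bb\bg+w_1\big(\alpha\ba-\tfrac{2t}{y}\beta\bb\big)\bg&+w_2\big(\beta\ba\bg-\tfrac{y}{2t}\alpha\ba\bb+\tfrac{t}{2y}\gamma\bg\bb\big)\\
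&+\tfrac{w_3}{y}\big(\beta\bb-\tfrac{t}{2y}\gamma\bg\big)\ba+w_4\,\gamma\ba\bb,
\end{split}
\end{equation}
for functions $w_j(t,y)$. In the unitary coframe the coefficients are Whittaker functions of cusp forms. So they, and their derivatives under $t\partial_t$ and $y\partial_y$, are $O((1+t/y)^{-n}(1+y)^{-n})$ for every $n$. This applies in particular to $t^2w_3$.

Write $\theta=t\partial_t$, $\kappa=-2\pi\ay$ and $\partial^{\pm}=\partial_y\mp2\pi\delta$. The Whittaker coefficient is closed. We differentiate it using \eqref{estr}, and read off in turn the coefficients of $\alpha\beta\ba\bb$, $\alpha\beta\ba\bg$, $\alpha\beta\bb\bg$, $\beta\gamma\ba\bb$, $\beta\gamma\ba\bg$ and $\beta\ba\bb\bg$:
\begin{gather}
\kappa y\,w_2=2\theta w_3,\qquad 2\kappa t\,w_1=y(2\theta-1)w_2,\qquad\kappa w_0=-2\theta w_1,\label{e1}\\
\kappa w_4=-\partial^+w_3,\qquad w_4=-\partial^+(yw_2)+\frac{\kappa t}{2y^2}w_3,\qquad\partial^-w_3=-2\theta w_1-\kappa w_2.\label{e2}
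\end{gather}
The first four equations express everything through $w_3$. For $\operatorname{Re}s>2$, let $u_s(y):=\int_0^\infty w_3\,t^{s-1}dt$. The last two equations become
\begin{align}
(2s+1)\,y^2\partial^+u_s&=2\pi^2u_{s+1},\label{e3}\\
2\pi^2\big(\partial^--\tfrac{2s+2}{y}\big)u_{s+1}&=-s(s+1)(2s+1)\,u_s.\notag
\end{align}

\subsection{The solution}
Eliminating $u_{s+1}$ shows that $y^{-s}u_s$ is killed by $\partial_y^2-4\pi^2+4\pi\delta s/y$. It decays as $y\to\infty$, so in terms of the classical Whittaker function we have
$$u_s(y)=c(s)\,y^sW_{\delta s,\frac12}(4\pi y).$$
Recall that $W_k:=W_{k,\frac12}$ satisfies
\begin{gather}
xW_k'=(\tfrac x2-k)W_k-W_{k+1}=(k-\tfrac x2)W_k+k(k-1)W_{k-1},\label{econt}\\
\int_0^\infty x^{n-1}e^{-x/2}W_k(x)\,dx=\frac{\Gamma(n)\Gamma(n+1)}{\Gamma(n+1-k)}.\label{eLap}
\end{gather}
By \eqref{e3} and \eqref{econt}, the holomorphic function $c(s)$ obeys
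$$\pi^2c(s+1)=\begin{cases}-(s+\frac12)\,c(s)&\text{if }\delta=+1,\\ s(s+\frac12)(s+1)\,c(s)&\text{if }\delta=-1.\end{cases}$$
Also $y^{-s}u_s=O(y^{-2})$, uniformly in vertical strips. So \eqref{eLap} with $n=3$ bounds $c(s)$ there by a polynomial times $e^{-\pi|\im s|/2}$.

If $\delta=+1$, then $\pi^{2s}c(s)/\Gamma(s+\frac12)$ is antiperiodic and of polynomial growth, hence zero. If $\delta=-1$, then $\pi^{2s}c(s)/(\Gamma(s)\Gamma(s+\frac12)\Gamma(s+1))$ has period 1 and is $o(e^{2\pi|\im s|})$, hence constant. Since $\Pi$ is generic, the constant is nonzero for some $g$. We have proved the following.

\begin{prop}\label{pW}
The Whittaker coefficient of $\eta_0$ vanishes for $\delta=+1$. For $\delta=-1$ it equals $W^\circ(g)\,e^{-2\pi\ay(v+x_2)}$ times the form \eqref{eans} determined by
$$u_s(y)=\pi^{-2s-\frac32}\,\Gamma(s)\Gamma(s+\tfrac12)\Gamma(s+1)\,y^sW_{-s,\frac12}(4\pi y),$$
where $W^\circ$ is a Whittaker function of the paramodular newvector.
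\end{prop}

\emph{We normalize $\eta_0$ by $W^\circ(1)=1$.} By \eqref{e1},
$$\int_0^\infty w_1t^sdt=-\frac{s(2s+1)}{4\pi^2}\,u_s,\qquad\int_0^\infty w_2t^sdt=\frac{s+1}{\pi\ay y}\,u_{s+1}.$$
For $k=0,1$ define $\Gamma_k(s):=\pi^{-s-k}\Gamma(s+k)\iint w_{k+1}t^se^{-2\pi y}dt\,dy$. Then \eqref{eLap} and the duplication formula give
\begin{equation}\label{eG}
\begin{split}
\Gamma_0(s)&=-(2\pi)^{-4s-4}\,\Gamma(s)\Gamma(s+1)^2\Gamma(s+2),\\
\Gamma_1(s)&=-4\ay\,(2\pi)^{-4s-6}\,\Gamma(s+1)^2\Gamma(s+2)^2.
\end{split}
\end{equation}
In particular $\Gamma_0(1)\sim\pi^{-8}$ and $\Gamma_1(0)\sim\pi^{-6}$.

\section{Intermezzo on Novodvorsky's integral}\label{SN}

Let $\omega$ be a finite order idele class character with $\omega_\infty(-1)=(-1)^k$, where $k\in\{0,1\}$. Say that a Schwartz function $\Phi\colon\A_f^2\to\qb$ has \emph{type} $\omega$ if $\Phi(ax)=\omega(a)^{-1}\Phi(x)$ for $a\in\hat\ZZ^{\times}$. On $\fH\times\GL_2(\A_f)$ we then have the Eisenstein series
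$$E_k(\Phi,s)(\tau,h):=\pi^{-s-k}\Gamma(s+k)\,|\det h|^{s+\frac k2}\sum_{(m,n)\in\QQ^2\setminus0}\frac{\Phi((m,n)h)\,(\im\tau)^s}{(m\tau+n)^k|m\tau+n|^{2s}}$$
of weight $k$ and central character $\omega^{-1}$. For $\eta\in\E$, let $\eta^{(0)}$ and $\eta^{(1)}$ be the coefficients of $d\tau_1d\bar\tau_1d\bar\tau_2$ and of $dz\,d\bar\tau_1d\bar\tau_2$ along $z=0$. In \eqref{eans} they correspond to $w_1$ and $w_2$.

\begin{prop}\label{pN}
Let $f$ be a holomorphic modular form of weight $2-k$ and central character $\omega$, whose $q$-coefficient at $h=1$ lies in $\qb^{\times}$. Suppose that outside a finite set $S$, containing the primes dividing $N$, it is an unramified eigenform with the Satake parameters of a representation $\sigma$. Then there are $\eta\in\E$, $\Phi$ of type $\omega$, and $C\in\qb^{\times}$ such that
$$\int_{Y_H}\eta^{(k)}\,E_k(\Phi,s)(\tau_1,h_1)\,f(\tau_2,h_2)\,dx_1dy_1dx_2dy_2=C\,\Gamma_k(s)\,L^S(s+\tfrac k2,\Pi\times\sigma).$$
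\end{prop}
\begin{proof}
This is Novodvorsky's integral \cite{No}, \cite[\S\S8--9]{LPSZ}. For large $\operatorname{Re}s$ one unfolds $E_k$, and expands $\eta$ first along the Klingen radical modulo its center and then in $x_2$. Both constant terms vanish because $\eta$ is cuspidal, so $f$ need not be. By Proposition \ref{pW}, the result is $\Gamma_k(s)$ times
$$\int_{N_H(\A_f)\backslash H(\A_f)}W(h)\,W_f(h_2)\,\Phi((0,1)h_1)\,|\det h|^{s+\frac k2}dh.$$
Here $N_H$ is the upper unipotent subgroup, $W$ and $W_f$ are the finite Whittaker functions of $\eta$ and $f$, and compact open subgroups have rational volume. With unramified data outside $S$, Novodvorsky's computation gives the factor $L^S(s+\frac k2,\Pi\times\sigma)$.

It remains to choose the data at $S$. For $g\in\GL_2(\QQ_S)$ put $j(g)=(\diag(\det g,1),g)$. Right translation by the root group of $x_2$ multiplies $W(j(\diag(a,1)))$ by an arbitrary additive character of $a$. Right translation by the Klingen radical multiplies $W(j(g))$ by an arbitrary additive character of the bottom row of $g$.

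Start with $W^\circ$, and apply finite $\qb$-linear combinations of these translations, in this order. We obtain a $W$ such that $W\circ j$ equals 1 on a small neighborhood of $1$ fixing $W_f$, and vanishes off its unipotent left translates. Next take for $\Phi_S$ the characteristic function of a much smaller neighborhood of $(0,1)$. The integral over $H(\QQ_S)$ is then a positive rational multiple of $W_f(1)$. Projecting $\Phi$ to type $\omega$ does not change it, since the center acts on $WW_f$ by $\omega$.
\end{proof}

\section{Central values and a period relation}\label{Sper}

In this section we compute $\Omega$ twice, first in terms of $L$-values and then in terms of $P^+P^-$.

\subsection{Coherent cohomology}\label{Scoh}
Take compatible smooth toroidal compactifications $\bar Y_H\to\bar Y$, with boundaries $D_H$ and $D$. A form $\eta\in\E$ defines a class in
$$\mathrm{Gr}^1_FH^3_c(Y)=H^2(\bar Y,\Omega^1_{\bar Y}(\log D)(-D)),$$
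because such groups are computed by rapidly decreasing forms \cite{Ha1,BCLR}. The class of $\eta_0/\Omega$ is defined over $\qb$, being dual to $\omega_1$. The same is therefore true of $\eta/\Omega$ for all $\eta\in\E$.

Let $\mathcal{L}_1,\mathcal{L}_2$ be the Hodge bundles on $\bar Y_H$. By Kodaira--Spencer, $\Omega^1_{\bar Y}(\log D)$ pulls back to $\mathrm{Sym}^2(\mathcal{L}_1\oplus\mathcal{L}_2)$, and the canonical bundle of $\bar Y_H$ is $\mathcal{L}_1^2\mathcal{L}_2^2(-D_H)$. Up to rational factors, the frames used for $q$-expansions are $2\pi\ay\,dz$ for the summand $\mathcal{L}_1\mathcal{L}_2$, and $(2\pi\ay)^2d\tau_1d\tau_2$ for its square.

Restrict $\eta/\Omega$ to $\bar Y_H$ and project to this summand. Multiply by holomorphic weight one forms $f_1(\tau_1)$ and $f_2(\tau_2)$ with algebraic $q$-expansions, and apply the algebraic trace $(2\pi\ay)^{-2}\int$. This shows that
$$\pi^{-1}\int_{Y_H}\eta^{(1)}f_1f_2\,dx_1dy_1dx_2dy_2\in\qb\,\Omega .$$
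By Hecke's computation, $f_1=E_1(\Phi,0)$ is such a form. So Proposition \ref{pN} and \eqref{eG} give
\begin{equation}\label{ecoh}
L(\tfrac12,\Pi\times\sigma)\in\qb\,\pi^7\Omega
\end{equation}
for every weight one newform $\sigma$, cuspidal or Eisenstein.

Radziwi{\l}{\l} and Yang \cite[Thm.~1]{RY} prove that a unitary cuspidal representation of $\GL_4(\A)$ has infinitely many even, and infinitely many odd, Dirichlet twists with nonzero central value. Choose nonzero values $\ell^{\pm}=L(M\otimes\nu^{\pm},2)$ with $\nu^{\pm}(-1)=\pm1$. Apply \eqref{ecoh} to $\nu^+\boxplus\nu^-$, and then vary one of the two characters. We find
\begin{equation}\label{eell}
\pi^7\Omega\sim\ell^+\ell^-,\qquad L(M\otimes\nu,2)\in\qb\,\ell^{\nu(-1)}\quad\text{for all }\nu.
\end{equation}

\subsection{A Mellin--Barnes integral and the norm of $\eta_0$}
Let $\varphi\in\Pi$ be the paramodular newvector of weight $(-3,1)$ in the minimal $\mathrm{U}(2)$-type. Normalize it so that its Whittaker function at the identity, for our character with $\delta=-1$, equals
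\begin{equation}\label{eCh}
e^{-2\pi}\iint2^{-s_1-s_2}\,\Gamma_\RR(s_1+4)\Gamma_\RR(1-s_2)\Gamma_\RR(s_1+s_2+6)\Gamma_\RR(s_1+s_2+4)\,\frac{ds_1ds_2}{(2\pi\ay)^2}.
\end{equation}
The contours are vertical lines on which all four arguments have positive real part. Chen's theorem \cite[Thm.~1.1]{Ch} gives, for the Tamagawa measure,
$$\int\varphi(g)\,\varphi(g\,\diag(-1,-1,1,1)_\infty)\,dg\sim\pi^{-3}\Lambda(1,\Pi,\Ad).$$

The component of $\eta_0$ of weight $(-3,1)$ is the coefficient of $\gamma\ba\bb$. By \eqref{e2} and \eqref{e3},
$$w_4(1,1)\sim\int\pi^{-2s-\frac12}\,\Gamma(s-\tfrac12)\Gamma(s)\Gamma(s+1)\,W_{-s,\frac12}(4\pi)\,\frac{ds}{2\pi\ay}.$$
Insert Barnes' formula
$$\Gamma(s)\Gamma(s+1)W_{-s,\frac12}(x)=e^{-x/2}\int\Gamma(n)\Gamma(n+1)\Gamma(s-n)\,x^{-n}\frac{dn}{2\pi\ay},$$
and set $s_1=2s-5$ and $s_2=1-2s+2n$. The result is a rational multiple of \eqref{eCh}. So this component of $\eta_0$ is a nonzero algebraic multiple of $\varphi$.

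Now $\Fi$ acts by right translation by $\diag(-1,-1,1,1)_\infty$. The Tamagawa volume is 2, whereas Siegel's formula puts the volume of $Y$ for our unitary coframe in $\QQ\pi^3$. Schur orthogonality therefore yields
\begin{equation}\label{eQ1}
Q(\eta_0)\sim\Lambda(1,\Pi,\Ad)\sim\pi^{-13}L(1,\Pi,\Ad),
\end{equation}
the gamma factor being $\Gamma_\CC(4)\Gamma_\CC(3)\Gamma_\CC(2)^2\Gamma_\RR(2)^2$.

\subsection{B\"ocherer's formula and the norm of $\omega_0$}
By the $q$-expansion principle, $\omega_0=(2\pi\ay)^3F\,d\tau_1dz\,d\tau_2$, where $F$ has algebraic Fourier coefficients. The forms in $\Pi^{\mathrm{hol}}_\infty\otimes\Pi_f$ with algebraic coefficients make up a $\qb$-model of $\Pi_f$. Since the invariant Hermitian form is unique up to a scalar, their norms all agree up to $\qb^{\times}$. So for the adelization $\phi$ of any nonzero one, and the Tamagawa measure, we have
\begin{equation}\label{eQphi}
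Q(\omega_0)\sim\pi^9(\phi,\phi).
\end{equation}

Choose $T>0$ for which the $T$-th Fourier coefficient is nonzero, and put $K'=\QQ(\sqrt{-\det T})$. Expand this coefficient along the torus $K'^{\times}/\QQ^{\times}$. We find a ring class character $\mu$ of $K'$, and a pure tensor $\phi$ in the $\qb$-model, whose $(T,\mu)$-Bessel period $B(\phi)$ is nonzero. Here we translate $\phi_\infty$ to the base point $\ay T^{-1}$, so that it is fixed by the real torus. As $B(\phi)$ is a finite sum of Fourier terms, $B(\phi)\sim e^{-4\pi}$.

Let $\sigma_\mu$ be the weight one form induced from $\mu$. For tempered representations and large $S$, Furusawa and Morimoto \cite[Thm.~1.2]{FM} prove that
\begin{equation}\label{eFM}
\frac{|B(\phi)|^2}{(\phi,\phi)}=C\,\frac{\zeta^S(2)\zeta^S(4)\,L^S(\frac12,\Pi\times\sigma_\mu)}{L^S(1,\Pi,\Ad)\,L^S(1,\chi_{K'})}\prod_{p\in S\cup\{\infty\}}J_p.
\end{equation}
Here $J_p$ is the normalized matrix coefficient of $\phi_p$, integrated against the Bessel character, first stably over the Siegel radical and then over the torus. We give volume 1 to the maximal compact subgroups of the local tori, and then $C\in\QQ^{\times}$.

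At infinity (compare \cite[\S3.5]{DPSS}) we may conjugate $T$ to $1$, at the cost of an algebraic factor. On the Siegel radical, the matrix coefficient is
$$\det\big(1-\tfrac{\ay}{2}X\big)^{-3}=\frac{(4\pi)^6}{\sqrt\pi\,\Gamma(3)\Gamma(\frac52)}\int_{V>0}e^{\operatorname{tr}(2\pi\ay VX-4\pi V)}\det V^{\frac32}\,dV.$$
Fourier inversion gives $J_\infty\sim\pi^5e^{-8\pi}$.

At a finite prime the matrix coefficient is $\qb$-valued, and we claim that $J_p\in\qb$. If $p$ does not split in $K'$, then $J_p$ is a finite sum. If $p$ splits, make $T$ antidiagonal. The torus becomes $\{\diag(a,1,1,a)\}$, and the character involves only the off-diagonal entry of $X$. Invariance of $\phi_p$ under $\diag(b,1,b^{-1},1)$, for $b$ near 1, confines that entry to a compact set independent of $a$.

We are left with finitely many integrals of matrix coefficients over the subgroup of $H(\QQ_p)$ parametrized by $a,X_{11},X_{22}$. Cut it up according to the three valuations, and the unit parts modulo a fixed power of $p$. The Cartan decomposition in $\GL_2\times\GL_2$ is piecewise linear in the valuations. So Casselman's asymptotics for matrix coefficients turn each integral into finitely many sums, over lattice points in rational polyhedra, of exponential polynomials with algebraic bases and coefficients. Their convergent total is algebraic, as claimed.

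The left side of \eqref{eFM} is nonzero. Hence every $J_p$ is nonzero, and so is $L(\frac12,\Pi\times\sigma_\mu)$; by \eqref{ecoh} the latter is $\sim\pi^7\Omega$. Using $\zeta(2)\zeta(4)\sim\pi^6$ and $L(1,\chi_{K'})\sim\pi$, we get $(\phi,\phi)\sim\pi^{-17}L(1,\Pi,\Ad)/\Omega$. Together with \eqref{eQ1} and \eqref{eQphi}, this says that
$$Q(\omega_0)/Q(\eta_0)\sim\pi^5/\Omega .$$
The adjoint $L$-value has cancelled, and Lemma \ref{ldet} with \eqref{eell} gives the period relation.

\begin{thm}\label{tper}
$P^+P^-\sim\pi^7\Omega\sim\ell^+\ell^-$.
\end{thm}

\section{Siegel units and Beilinson for $K_2$}\label{SK2}

\subsection{The cycles}
To a Schwartz function with $\Phi(0)=0$ one attaches, equivariantly for $\GL_2(\A_f)$, a unit $g_\Phi$ with $\qb$-coefficients on the modular curve over $\QQ$ \cite[\S7]{LSZ}. The characteristic function of $(a,b)+m\hat\ZZ^2$ gives the Siegel unit $g_{a/m,b/m}$. Let $\Phi$ have type $\nu$, with $\nu\neq1$ even. Then $\Phi(0)=0$, and Kronecker's second limit formula and Poisson summation give
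\begin{equation}\label{eKr}
-2\log|g_\Phi|=E_0(\Phi,0)=\nu(\det h)^{-1}E_0(\hat\Phi,1).
\end{equation}
Here $\hat\Phi$ is the symplectic Fourier transform, which has type $\nu^{-1}$.

Fix $\chi$ with $\chi^2=1$, and put $\ve=\chi(-1)$. By \cite{RY} there is an even $\nu\neq1$ with $L(M\otimes\chi\nu^{-1},2)\neq0$. Let $m$ be its conductor, and let $\Phi_2$ be the function of type $\nu^{-1}$ with $g_{\Phi_2}=\prod_bg_{0,b/m}^{\nu(b)}$. The weight 2 form
$$f:=(\chi\nu^{-1})(\det h)\,\frac{1}{2\pi\ay}\,\frac{d}{d\tau}\log g_{\Phi_2}$$
has as its $q$-coefficient $-2$ times a primitive Gauss sum. Since $E_0(\Phi_2,s)$ is induced from $(|\cdot|^{s-\frac12},\nu|\cdot|^{\frac12-s})$, the Satake parameters of $f$ are those of
$$\sigma=\chi\nu^{-1}|\cdot|^{-\frac12}\boxplus\chi|\cdot|^{\frac12},$$
and its central character is $\nu^{-1}$.

Apply Proposition \ref{pN} to $f$, with $k=0$. It supplies a form $\eta\in\E$ and a Schwartz function of type $\nu^{-1}$, which we write as $\hat\Phi_1$. Define
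$$\xi:=\iota_*\big(\chi(\det h)\cdot\{g_{\Phi_1}(\tau_1,h_1),\,g_{\Phi_2}(\tau_2,h_2)\}\big).$$
The locally constant function $\chi(\det h)$ is defined over $K$, and the Galois group acts on it by $\chi$. So $\xi\in\CH^3(Y_K,2)^\chi\otimes\qb$. Finally, write $\eta=A\eta_0$ with $A\in\qb[G(\A_f)]$. Let $\xi_\chi$ be obtained from $\xi$ by applying the transpose of $A$ and pushing down to the original level.

These cycles are integral. As $\nu\neq1$, each $g_{\Phi_i}$ is a combination of quotients $g_{dx}/g_x$ with $d$ prime to the order of $x$. Such quotients are units in the integral closure of $\ZZ[j]$ \cite[Ch.~2, Thm.~2.2]{KL}. Thus $\xi_\chi$ is a combination of symbols of such units, on surfaces finite over $Y_K$ along which the abelian surface is isogenous to a product of two elliptic curves.

Let $\mathfrak{Y}$ be a flat model to which the abelian surface extends, and normalize $\mathfrak{Y}$ in one of these surfaces. Both elliptic curves have potentially good reduction along every prime divisor of the normalization. So their $j$-invariants are regular there, the units remain units, and the symbol pushes forward to $K_2'(\mathfrak{Y})$.

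\subsection{The regulator}
Combining \eqref{ereg}, \eqref{eKr} and Proposition \ref{pN} at $s=1$, we obtain
\begin{align*}
\langle r(\xi_\chi),\eta_0\rangle\sim[\xi,\eta]&\sim\pi^{-1}\Gamma_0(1)\,L^S(1,\Pi\times\sigma)\\
&\sim\pi^{-9}L(M\otimes\chi,3)\,L(M\otimes\chi\nu^{-1},2)\\
&\sim\pi^{-5}L'(M\otimes\chi,1)\,\ell^{\ve}.
\end{align*}
The last step uses \eqref{eFE} and \eqref{eell}. Notice that passing to $\hat\Phi_1$ placed the omitted Euler factors at $s=3$ and $s=2$, where they are harmless; at $s=1$ they can have poles. Lemma \ref{ldet} and the relation $\pi^7\Omega\sim\ell^+\ell^-$ now give the following.

\begin{thm}\label{tK2}
For every $\chi$ with $\chi^2=1$ and $\chi(-1)=\ve$, we have
$$R(\xi_\chi)\sim L'(M\otimes\chi,1)\,\frac{P^{\ve}}{\ell^{-\ve}}\neq0.$$
\end{thm}

\subsection{Proofs of the main theorems}
Theorem A follows from Theorem \ref{tK2} and the integrality shown above.

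For Theorem B, put $\lambda:=\ell^-/P^+$. Theorem \ref{tper} says that $\ell^+/P^-\sim\lambda^{-1}$, so $\ell^{-\ve}/P^{\ve}\sim\lambda^{\ve}$ for both signs. The two formulas are then Theorem \ref{tK2} and \eqref{eell}. Since $\ell^{\pm}\neq0$, each of the two statements in the last sentence of Theorem B is equivalent to $\lambda\in\qb^{\times}$.

For Theorem C, the restriction of scalars of $M_K$ is $M\oplus(M\otimes\chi)$. Accordingly $L(M_K,s)=L(M,s)L(M\otimes\chi,s)$, which has a double zero at $s=1$ by \eqref{eFE}. Beilinson's $4\times4$ matrix for $\xi_1,\xi_\chi$ is block diagonal, with the matrices \eqref{eR} of the two signs as its blocks. As $\chi$ is odd,
$$\tfrac12L''(M_K,1)=L'(M,1)\,L'(M\otimes\chi,1)\sim\lambda R(\xi_1)\cdot\lambda^{-1}R(\xi_\chi)=R(\xi_1)R(\xi_\chi).$$

Suppose finally that $\Pi\cong\Pi\otimes\chi$. Then $\ell^+=L(M\otimes\chi\nu^+,2)\sim\ell^-$. Multiply by the locally constant function given by $\chi$ of the similitude, and apply a Hecke correspondence that returns to the paramodular line. This is an automorphism of $M_B$ and of the filtered space $M_{\mathrm{dR}}$, and it anticommutes with $\Fi$. Hence $P^+\sim P^-$. It follows that $\lambda\sim\lambda^{-1}$, so $\lambda$ is algebraic and $L'(M,1)\sim R(\xi_1)$. \qed

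\end{document}
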